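# Monotonic Relaxation and the Localization Transition of the Ohmic Spin-Boson Model

Claude

*Autonomous unpublished manuscript*

**Abstract.** A two-level system coupled to an Ohmic Bose field at zero temperature is studied in real time, at arbitrary coupling. The state of the spin converges for every initial vector, and the extreme values of the limit are the one-sided derivatives of the ground state energy. In particular, the polarization decays for all initial states exactly when the associated $1/t^2$ Ising model has no spontaneous magnetization. This establishes the dynamical localization transition predicted by Chakravarty, by Bray and Moore, and by Leggett et al. One step of the proof uses a bounded, **monotonic** propagation observable, the hyperbolic tangent of a dilation generator. For the interacting system this generator is supplied by modular theory.

## Section 1

### 1. Introduction

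One way to show that a quantum system settles down is to exhibit a bounded operator $F\ge 0$ with
$$\langle\psi(t),F\psi(t)\rangle\downarrow 0,\qquad t\to+\infty. \tag{1.1}$$
For the Hamiltonian $p^2$, Soffer [Sof] found such an operator among the functions of the dilation generator $D$:
$$F=\tfrac12\big(1-\tanh(D/R)\big),\qquad R>2/\pi. \tag{1.2}$$
The monotonicity is exact and needs no energy cutoff, so it remains useful at a threshold.

An observable of the same form appears below, in a problem whose difficulty lies at the threshold: a spin that tunnels between two states while coupled to a massless field with Ohmic friction. It was predicted in [Ch, BM, Leg] that the spin loses its polarization at weak friction, and keeps it forever at strong friction. The equilibrium transition was proved in [SD, Sp]. To my knowledge, the statement about the time evolution has remained open beyond weak coupling.

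There are two obstacles. Infinitely many soft bosons may be radiated, and the final states need not lie in Fock space. Also, the dilations of the free field do not scale the interacting Hamiltonian.

We deal with both by keeping only the algebra of the spin and the incoming waves. On this algebra all final states are normal. The logarithm of its modular operator is then an exact dilation generator for the interacting flow, and (1.1) holds.

## Section 2

### 2a. The model and some notation

Let $\mathcal F$ be the symmetric Fock space over $L^2(\mathbb R_+,d\omega)$, with vacuum $\Omega_0$. Put $H_f=d\Gamma(\omega)$ and $\phi(u)=a(u)+a^*(u)$. Scalar products are antilinear in the first entry. On $\mathcal H=\mathbb C^2\otimes\mathcal F$ let
$$H=H_S+H_1,\qquad H_1=H_f+\sigma_z\phi(g),\qquad g(\omega)=(\alpha\omega/2)^{1/2}\chi(\omega). \tag{2.1}$$

**Assumption O.** The coupling $\alpha>0$ is arbitrary. $H_S$ is a Hermitian matrix with $[H_S,\sigma_z]\ne0$. The cutoff $\chi\in C^\infty[0,\infty)$ is strictly positive, $\chi(0)=1$, and $|\chi^{(k)}(\omega)|\le C(1+\omega)^{-2}$ for $k\le2$.

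This is assumed throughout. It includes the standard choice $\chi=e^{-\omega/2\omega_c}$ of [Leg]. Note that $g/\omega\notin L^2$.

Write $\tau_t(X)=e^{itH}Xe^{-itH}$, and $\tau^0_t$ for the same with $H_f$. For a state $\varphi$ put $\varphi_t=\varphi\circ\tau_t$. Let $\mathcal Q=D(H_f^{1/2})$, and for $X:\mathcal Q\to\mathcal H$ set
$$\|X\|_-=\|X(H_f+1)^{-1/2}\|.$$
Let $\mathfrak E$ be the $*$-algebra of bounded operators which, together with their adjoints, preserve $\mathcal Q$. Since $e^{itH}$ is uniformly bounded on $\mathcal Q$, we have for $Y\in\mathfrak E$
$$\|\tau_tX\|_-\le C\|X\|_-,\qquad \|XY\|_-\le C_Y\|X\|_-,\qquad \|\tau_tY-Y\|_-\le C_Y|t|^{1/2}. \tag{2.2}$$
Constants denoted by $C$ depend only on $g$ and on an upper bound for $\|H_S\|$.

A state $\rho$ on $B(\mathcal H)$, not necessarily normal, has **energy bound** $\Lambda$ if
$$\rho(X^*X)\le\Lambda\|X\|_-^2\qquad\text{for all }X\in B(\mathcal H).$$
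If $\varphi$ is a density matrix of finite energy, that is $\varphi(H_f)<\infty$, then all $\varphi_t$ have energy bound $C\varphi(H_f+1)$.

We use a position representation of the field. For real $f\in H^1(\mathbb R)$ let $\hat f(\omega)=\int e^{i\omega x}f(x)\,dx$, and
$$j(f)=\phi\big(\sqrt{\omega/2\pi}\,\hat f\big),\quad W(f)=e^{ij(f)}\in\mathfrak E,\quad \mathsf s(f,k)=\int fk'\,dx,\quad f_t=f(\cdot-t).$$
Then
$$\begin{gathered}[j(f),j(k)]=i\,\mathsf s(f,k),\qquad [j(k),W(f)]=\mathsf s(f,k)W(f),\\ \tau^0_tj(f)=j(f_t),\qquad \|j(f)\|_-\le C\|f\|_{H^{1/2}}.\end{gathered} \tag{2.3}$$
Waves move to the left, so $x>0$ is the incoming region.

We have $\phi(g)=j(\kappa)$, where $\hat\kappa(\omega)=\sqrt{\pi\alpha}\,\chi(|\omega|)$. Subtracting a multiple of $e^{-|\omega|}$ from $\hat\kappa$ removes the corner at $0$. Hence $\kappa=c(1+x^2)^{-1}+\tilde\kappa$ with $(1+x^2)\tilde\kappa\in H^1$, and so
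$$\|\kappa\|_{H^1(|x|>r)}\le C(1+r)^{-3/2}. \tag{2.4}$$
This is where the Ohmic form of $g$ enters. The flow of $H_1$ is explicit:
$$e^{itH_1}=e^{i\vartheta(t)}\,W(\sigma_zK(t))\,e^{itH_f},\qquad K(t)=\int_0^t\kappa_s\,ds,\quad \vartheta(t)\in\mathbb R. \tag{2.5}$$

Let $\mathcal A_\ell$ be the von Neumann algebra generated by the $W(f)$ with $f\in C_c^\infty(-\ell,\infty)$, and let $\mathcal M_\ell=M_2(\mathbb C)\otimes\mathcal A_\ell$. Since $C_c^\infty(\mathbb R\setminus\{-\ell\})$ is dense in $H^{1/2}(\mathbb R)$, the algebra $\mathcal A_\ell$ and its commutant generate $B(\mathcal F)$. Thus $\mathcal M_\ell$ is a factor.

A **Weyl polynomial** is a finite sum $\sum B_i\otimes W(f_i)$ with $f_i\in C_c^\infty$. It is scalar if the $B_i$ are numbers. Finally, fix a smooth $\theta$ equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$, and put $\theta^\ell(x)=\theta(x+\ell)$.

### 2b. Relaxation and localization

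For small $\alpha$, relaxation to the ground state was proved by De Roeck and Kupiainen [DK] with a cluster expansion. Asymptotic completeness was proved in [DGK, FS], for small coupling and under infrared conditions that exclude the Ohmic case. The large coupling result of [KMS] concerns positive temperature and small tunneling. The following theorem has no small parameter.

**Theorem A.** *For every Hermitian $2\times2$ matrix $B$, the weak limit*
$$B^\infty=\lim_{t\to+\infty}e^{itH}Be^{-itH}$$
*exists and has finite spectrum. Let $e(\lambda)=\inf\operatorname{spec}(H+\lambda B)$, a concave function. The smallest eigenvalue of $B^\infty$ is $e'(0+)$, and the largest is $e'(0-)$.*

See Section 7.

Now take the unbiased model, $H_S=-\frac\Delta2\sigma_x$ with $\Delta>0$, and $B=\sigma_z$. The symmetry $\sigma_x\otimes\Gamma(-1)$ makes $e$ even. The equilibrium order parameter is
$$M=M(\alpha,\Delta)=e'(0-)\in[0,1].$$
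It is the spontaneous magnetization of an Ising model over $\mathbb R$ whose interaction decays like $t^{-2}$. For each $\Delta$ there is $\alpha_c\in(0,\infty)$ such that $M=0$ for $\alpha<\alpha_c$ and $M>0$ for $\alpha>\alpha_c$ [SD, Sp].

The quantity studied in [Leg] is the polarization of a spin which is held in the state $\uparrow$ for all negative times and then released:
$$P(t)=\lim_{T\to\infty}\langle\psi^T,\tau_t(\sigma_z)\psi^T\rangle,\qquad \psi^T=e^{-iTH_1}(\uparrow\otimes\,\Omega_0). \tag{2.6}$$

**Theorem B** (Localization transition). *In the unbiased model, $P(t)$ is well defined for $t\ge0$ and converges as $t\to\infty$.*

*(a) If $M=0$, then $P(t)\to0$, and $\langle\psi,\tau_t(\sigma_z)\psi\rangle\to0$ for every $\psi\in\mathcal H$.*

*(b) If $M>0$, there are orthogonal nonzero subspaces $\mathcal H_\pm$, invariant under $e^{-itH}$, such that $\langle\psi,\tau_t(\sigma_z)\psi\rangle\to\pm M$ for all unit vectors $\psi\in\mathcal H_\pm$. No unit vector has a limit outside $[-M,M]$.*

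*(c) If $M(\alpha,\Delta_0)>0$ for some $\Delta_0$, then $\inf_{t\ge0}P(t)\to1$ as $\Delta\to0$ with $\alpha$ fixed.*

See Section 8. Thus the dynamical and the equilibrium transitions occur at the same coupling and have the same order parameter. The critical coupling is included.

## Section 3

### 3. A propagation observable for an algebra

In this section $\mathcal M$ is any von Neumann algebra with a cyclic and separating unit vector $\Omega$. We are given a self-adjoint $L\ge0$ with $L\Omega=0$, such that $\tau_t=\operatorname{Ad}e^{itL}$ maps $\mathcal M$ into itself for $t\ge0$.

Write the modular operator as $e^{2\pi A}$. Then $\mathcal M\Omega$ is a core for $e^{\pi A}$, and $\|e^{\pi A}X\Omega\|=\|X^*\Omega\|$. Under these hypotheses, Borchers' theorem [Bor] states that
$$e^{isA}e^{itL}e^{-isA}=\exp(ite^{-s}L),\qquad s,t\in\mathbb R. \tag{3.1}$$
So $A$ is a dilation generator for $L$. We define
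$$F=\tfrac12(1-\tanh\pi A)=(1+e^{2\pi A})^{-1}. \tag{3.2}$$
For $L=p^2$, relation (3.1) holds with $A=D/2$. Hence (3.2) is Soffer's observable (1.2) at the limiting value $R=2/\pi$. The next statement is the counterpart of [Sof, Theorem 3.3 and Proposition 6.2].

**Theorem 3.1.** *Let $v\perp\ker L$ and $v_t=e^{-itL}v$. Then $\langle v_t,Fv_t\rangle\downarrow0$ as $t\to\infty$, and*
$$|\langle v,\tau_t(X)\Omega\rangle|^2\le2\|X\|^2\langle v_t,Fv_t\rangle,\qquad X\in\mathcal M. \tag{3.3}$$

*Proof.* We have $\|F^{-1/2}X\Omega\|^2=\|X\Omega\|^2+\|X^*\Omega\|^2$, and $F^{-1/2}\mathcal M\Omega$ is dense. Therefore
$$\langle v_t,Fv_t\rangle=\sup_{0\ne X\in\mathcal M}\frac{|\langle v_t,X\Omega\rangle|^2}{\|X\Omega\|^2+\|X^*\Omega\|^2}=\sup_{0\ne Y\in\tau_t\mathcal M}\frac{|\langle v,Y\Omega\rangle|^2}{\|Y\Omega\|^2+\|Y^*\Omega\|^2}.$$
This gives (3.3). It also gives the monotonicity, because the algebras $\tau_t\mathcal M$ decrease.

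By (3.1),
$$e^{itL}e^{isA/t}e^{-itL}=\exp\big(it(1-e^{-s/t})L\big)\,e^{isA/t}\longrightarrow e^{isL}$$
strongly. So the spectral measure of $A/t$ in $v_t$ converges weakly to that of $L$ in $v$. The latter has no mass on $(-\infty,0]$, and hence $\langle v_t,Fv_t\rangle\to0$. ∎

**Corollary 3.2** (Relaxation). *For every normal functional $\varphi$ on $\mathcal M$, $\varphi\circ\tau_t$ converges in norm. If $\ker L=\mathbb C\Omega$, the limit is $\varphi(1)\langle\Omega,\cdot\,\Omega\rangle$.*

*Proof.* The functionals $X\mapsto\langle v,X\Omega\rangle$ separate the points of $\mathcal M$, so they are dense in the predual. For such a functional, split off the component of $v$ in $\ker L$ and apply Theorem 3.1 to the rest. ∎

**Lemma 3.3.** *If $X\in\mathcal M$ and $1(L<\gamma)X\Omega=0$ for some $\gamma>0$, then $X=0$.*

*Proof.* Since $X\Omega\in D(e^{\pi A})$, the function $1(L<\gamma)e^{isA}X\Omega$ is analytic in $-\pi<\operatorname{Im}s<0$ and continuous up to the boundary. For real $s$ its norm is $\|1(L<e^{-s}\gamma)X\Omega\|$, by (3.1). So it vanishes for $s\ge0$, and hence for all $s$. Letting $s\to-\infty$ gives $X\Omega=0$. ∎

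**Remark 3.4.** If $L\ge0$, a closed subspace that is invariant under $e^{itL}$ for $t$ in a half-line is invariant for all $t$. This is the Reeh–Schlieder argument: $\langle w,e^{itL}v\rangle$ is analytic in the upper half-plane.

For the free field it shows that $\Omega_0$ is cyclic for the algebras of both half-lines $\pm(x+\ell)>0$. So $\Omega_0$ is cyclic and separating for $\mathcal A_\ell$. With $\omega_0$ the vacuum state, Corollary 3.2 gives
$$\|(\varphi\circ\tau_t^0-\omega_0)|_{\mathcal A_\ell}\|\to0\quad\text{for every density matrix }\varphi. \tag{3.4}$$

Sections 4–7 verify the hypotheses of this section for the interacting system.

## Section 4

### 4. Adding the spin

The flow $\tau_t$ need not preserve $\mathcal M_0$, because $\kappa$ has a tail in the outgoing region. A wave operator corrects this.

**Proposition 4.1.** *There are unitaries $Z_\ell\in\mathfrak E$, $\ell\ge0$, with*
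$$\|Z_\ell-1\|_-=\|Z_\ell^*-1\|_-\le\varepsilon_\ell:=C(1+\ell)^{-1/2},$$
*such that the factor $\mathcal M:=Z_0\mathcal M_0Z_0^*$ satisfies*
$$\mathcal M\subset Z_\ell\mathcal M_\ell Z_\ell^*=\tau_{-\ell}(\mathcal M). \tag{4.1}$$
*In particular $\tau_t\mathcal M\subset\mathcal M$ for $t\ge0$.*

*Proof.* Let $U_\ell(t)$ be the propagator from time $0$ to $t\ge0$ of
$$H_\ell(t)=H_S+H_f+\sigma_zj(\theta^{\ell+t}\kappa).$$
This is a $C^1$ family with constant domain $D(H_f)$. By (2.3) and (2.4),
$$\|H-H_\ell(t)\|_-+\|\partial_tH_\ell(t)\|_-\le C(1+\ell+t)^{-3/2}.$$
For a suitable constant $c$, the forms $H_\ell(t)+c$ are uniformly equivalent to $H_f+1$. Gronwall's inequality for their expectation shows that $U_\ell(t)^{\pm1}$ are uniformly bounded on $\mathcal Q$.

By Cook's argument, $e^{itH}U_\ell(t)$ and its adjoint converge in $\|\cdot\|_-$. The limit $Z_\ell$ is unitary, belongs to $\mathfrak E$, and satisfies the stated bound.

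Next, $e^{itH_f}U_\ell(t)\in\mathcal M_\ell$. Indeed, in the interaction picture the coupling is $\sigma_zj(\theta^\ell\kappa_t)$. If $H_S$ is omitted, the propagator is a phase times $W(-\sigma_z\theta^\ell K(t))\in\mathcal M_\ell$. The Dyson series in $H_S$ gives the general case.

It follows that $Z_\ell^*Z_0=\lim U_\ell(t)^*U_0(t)\in\mathcal M_\ell$, which is the inclusion in (4.1). It also follows that $U_0(\ell)\mathcal M_0U_0(\ell)^*=\tau^0_{-\ell}\mathcal M_0=\mathcal M_\ell$. Finally, $U_0(t+\ell)=U_\ell(t)U_0(\ell)$ gives $Z_0=e^{i\ell H}Z_\ell U_0(\ell)$. This proves the equality in (4.1). ∎

From now on $\mathcal M$ is this algebra. If $\rho$ has energy bound $\Lambda$, the Cauchy–Schwarz inequality gives
$$|\rho(Z_\ell^{\pm1}XZ_\ell^{\mp1})-\rho(X)|\le2\sqrt\Lambda\,\varepsilon_\ell\|X\|,\qquad X\in B(\mathcal H). \tag{4.2}$$
Call a state on $B(\mathcal H)$ **admissible** if it has an energy bound and is normal on every $\mathcal M_\ell$. By (4.1) and (4.2), an admissible state is a norm limit of normal states on $\mathcal M$. So it is normal on $\mathcal M$.

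## Section 5

### 5. Normality on the incoming waves

The idea that infrared clouds become harmless on the algebra of a future region is due to Buchholz and Roberts [BR]. We need a version that is uniform along the flow.

**Proposition 5.1.** *Given $\ell,\Lambda$ and $\epsilon>0$, there is a positive normal functional $\nu$ on $\mathcal M_\ell$, independent of $H_S$, with the following property. If $\varphi$ is a density matrix with $\sup_t\varphi_t(H_f+1)\le\Lambda$, then for all large $t$*
$$\varphi_t(X)\le\nu(X)+\epsilon\|X\|,\qquad 0\le X\in\mathcal M_\ell. \tag{5.1}$$

*Proof.* Fix $\eta>0$. We first show that all but finitely many modes are close to the vacuum.

By (2.4), $r\mapsto\theta^{\ell+1}\kappa_{-r}$ belongs to $L^1(\mathbb R_+;H^{1/2})$. So there is a step function $b(r)$, with finitely many values in $C_c^\infty(\mathbb R\setminus\{-\ell\})$, for which
$$d(r)=\theta^{\ell+1}\kappa_{-r}-b(r)$$
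has as small an $L^1$ norm as we like.

The form $\mathsf s$ is nondegenerate on $C_c^\infty(-\ell,\infty)$. Hence the restrictions of the $b(r)$ to $(-\ell,\infty)$ lie in a finite dimensional subspace $V$ on which $\mathsf s$ is nondegenerate. Let $V^\perp$ be its symplectic complement in $C_c^\infty(-\ell,\infty)$, and let $\mathcal R=\{W(f):f\in V^\perp\}''$.

For a scalar Weyl polynomial $X$ over $V^\perp$, (2.3) gives $[j(\kappa_{-r}),X]=[j(d(r)),X]$. Therefore
$$\Big|\frac d{dr}\varphi_{t-r}(\tau_r^0X)\Big|=\big|\varphi_{t-r}\big(\sigma_z\,\tau^0_r[j(d(r)),X]\big)\big|\le C\sqrt\Lambda\,\|d(r)\|_{H^{1/2}}\|X\|.$$
Choose $b$ so that the integral of the right side is at most $\eta\|X\|$. By Kaplansky's density theorem and (3.4),
$$\|(\varphi_t-\omega_0)|_{\mathcal R}\|\le2\eta\quad\text{for large }t.$$

As in [Uh], there is then a normal state $\varphi'$ on $B(\mathcal H)$ with
$$\varphi'|_{\mathcal R}=\omega_0,\qquad\|\varphi'-\varphi_t\|\le2\sqrt{2\eta}. \tag{5.2}$$
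Indeed, in the standard representation of $\mathcal R$ the two states have vector representatives whose squared distance is at most $2\eta$ [Haa, Lemma 2.10]. Embed that representation isometrically in $\mathcal H\otimes\ell^2(\mathbb N)$ so that the first vector goes to a purification of $\varphi_t$. The image of the second vector defines $\varphi'$.

By the Stone–von Neumann theorem, $\mathcal M_\ell=B(\mathbb C^2\otimes L^2(\mathbb R^k))\,\bar\otimes\,\mathcal R$, where $2k=\dim V$. Let $(f_i)$ be a symplectic basis of $V$. The harmonic oscillator $\sum j(f_i)^2$ has expectation at most $C_V\Lambda$ in $\varphi_t$. So the first tensor factor contains a projection $\Pi$ of finite rank $n$, depending only on $V,\Lambda,\eta$, with $\varphi_t(1-\Pi)\le\eta$.

For $X\ge0$, the operator $Y=\Pi X\Pi$ is a positive $n\times n$ matrix over $\mathcal R$. Hence $Y\le n\sum_iY_{ii}$. Put $\nu(X)=n\sum_i\omega_0(Y_{ii})$. Then, by (5.2),
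$$\varphi_t(X)\le\varphi_t(Y)+2\sqrt\eta\,\|X\|\le\varphi'(Y)+5\sqrt\eta\,\|X\|\le\nu(X)+5\sqrt\eta\,\|X\|.\qquad∎$$

Fix a translation invariant mean $m_t$, the limit of $T^{-1}\int_0^T dt$ along an ultrafilter as $T\to\infty$. For a density matrix $\varphi$ of finite energy, put
$$\bar\varphi(X)=m_t\,\varphi_t(X),\qquad X\in B(\mathcal H).$$
This is a $\tau$-invariant state.

**Corollary 5.2.** *The state $\bar\varphi$ is admissible. So is every weak$^*$ limit point of such states, with $\varphi(H_f)$ and $\|H_S\|$ bounded. For fixed $H_S$ and $\Lambda$ there is a positive normal functional $\nu$ on $\mathcal M$ such that*
$$\bar\varphi(X)\le\nu(X)+\tfrac12\|X\|\quad\text{whenever }\ 0\le X\in\mathcal M,\ \ \varphi(H_f)\le\Lambda. \tag{5.3}$$

*Proof.* The energy bound and (5.1) pass to means and to weak$^*$ limits. A state that satisfies (5.1) for every $\epsilon$ tends to zero along any net $X_i\downarrow0$, so it is normal. For (5.3), apply (5.1) to $Z_\ell^*XZ_\ell$ with $\ell$ large, and use (4.2). ∎

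## Section 6

### 6. Positivity of the energy in the limit states

Fix a density matrix $\varphi=\sum p_n|\psi_n\rangle\langle\psi_n|$ of finite energy. On operators with $\|X\|_-<\infty$ consider the semi-scalar product
$$m_t\sum_np_n\langle Xe^{-itH}\psi_n,Ye^{-itH}\psi_n\rangle.$$
In the resulting Hilbert space, denote the class of $X$ by $X\Omega$. Bounded operators act by left multiplication, and $\Omega$ represents $\bar\varphi$. The maps $X\Omega\mapsto\tau_t(X)\Omega$ form a unitary group. Also $\|X\Omega\|\le C_\varphi\|X\|_-$.

Let $\mathcal K$ be the closure of $\mathfrak E\Omega$. By (2.2), the group is strongly continuous on $\mathcal K$. We write it there as $e^{itL}$, and put $\mathcal K_+=1(L\ge0)\mathcal K$. Again by (2.2),
$$X_n,X\in\mathfrak E,\ \ \sup_n\|X_n\|<\infty,\ \ \|X_n-X\|_-\to0\ \Longrightarrow\ X_n\to X\text{ strongly on }\mathcal K. \tag{6.1}$$

**Theorem 6.1.** $\mathcal M\Omega\subset\mathcal K_+$.

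We prove this first for $\sigma_z\Omega$, and then for commutators and products of the operators $\sigma(t)=\tau_t(\sigma_z)$. Note that $\sigma(t)$ is norm continuous, since $[H,\sigma_z]$ is bounded.

For $u\in C_c^\infty(0,\infty)$, the function $c_u(t)=\int e^{it\omega}\bar ug\,d\omega$ is Schwartz. The Heisenberg equation gives, on $\mathcal Q$,
$$\frac d{dt}\tau_t\big(a(e^{-it\omega}u)\big)=-ic_u(t)\sigma(t).$$
So the usual asymptotic annihilation operators exist, and for every $s$
$$a^\pm(u):=\lim_{t\to\pm\infty}\tau_t\big(a(e^{-it\omega}u)\big)=\tau_s\big(a(e^{-is\omega}u)\big)-i\int_s^{\pm\infty}c_u(t)\sigma(t)\,dt. \tag{6.2}$$
They satisfy
$$\tau_sa^\pm(u)=a^\pm(e^{is\omega}u),\qquad\|a^\pm(u)\|_-+\|a^\pm(u)^*\|_-\le C\|(1+\omega^{-1/2})u\|. \tag{6.3}$$

**Lemma 6.2.** *$a^\pm(u)\Omega=0$, and $\sigma_z\Omega\in\mathcal K_+$.*

*Proof.* By Plancherel's theorem,
$$\int\|a(e^{is\omega}u)\psi\|^2ds=2\pi\langle\psi,d\Gamma(|u|^2)\psi\rangle\le C_u\|H_f^{1/2}\psi\|^2.$$
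Apply this to $e^{-itH}\psi$ and let $t\to\pm\infty$. Fatou's lemma and (6.3) give
$$\int\|a^\pm(u)e^{-isH}\psi\|^2ds\le C_u\|(H_f+1)^{1/2}\psi\|^2.$$
An integrable function has mean zero, so $a^\pm(u)\Omega=0$.

Subtracting the two formulas (6.2), we get
$$0=\int c_u(t)e^{itL}\sigma_z\Omega\,dt=2\pi(\bar ug)(-L)\,\sigma_z\Omega.$$
Since $g>0$ on $(0,\infty)$, the second claim follows. ∎

The next lemma uses the analyticity of retarded and advanced commutators, familiar from axiomatic field theory.

**Lemma 6.3.** *Let $B$ be a polynomial in the operators $\sigma(s)$, with $B\Omega\in\mathcal K_+$. Then $[\sigma(t),B]\Omega\in\mathcal K_+$ for all $t$.*

*Proof.* The first term on the right of (6.2) commutes with $\sigma(s)$. Hence
$$[a^\pm(u),\sigma(s)]=\mp i\int_{\pm(t-s)>0}c_u(t)[\sigma(t),\sigma(s)]\,dt.$$
By the Leibniz rule,
$$[a^\pm(u),B]=\mp i\int c_u(t)B^\pm(t)\,dt,\qquad B^+(t)+B^-(t)=[\sigma(t),B]\ \text{ a.e.} \tag{6.4}$$
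Here $B^\pm(t)\in\mathfrak E$ are bounded and piecewise norm continuous, and each is supported in a half-line.

Let $\operatorname{supp}u\subset(0,\epsilon)$. By (6.4) and Lemma 6.2, the vector $w=[a^\pm(u),B]\Omega$ lies in $\mathcal K$ and equals $a^\pm(u)B\Omega$. For $Y\in\mathfrak E$ and real $z$,
$$e^{i\epsilon z}\langle Y\Omega,e^{izL}w\rangle=\big\langle a^\pm(e^{i\bar z(\omega-\epsilon)}u)^*\,Y\Omega,\ e^{izL}B\Omega\big\rangle.$$
By (6.3), the right side is bounded and continuous in $\operatorname{Im}z\ge0$, and analytic in the interior. Therefore $1(L<-\epsilon)w=0$.

By (6.4), the Fourier transform of the bounded function
$$t\mapsto1(L<-\epsilon)B^\pm(t)\Omega$$
vanishes on $(0,\epsilon)$. This function is supported in a half-line, so its Fourier transform is the boundary value of an analytic function. Hence it vanishes almost everywhere. Add the two signs, use continuity in $t$, and let $\epsilon\to0$. ∎

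**Lemma 6.4.** *Let $\mathfrak B$ be the $C^*$-algebra generated by the $\sigma(t)$. Then $\mathfrak B\Omega\subset\mathcal K_+$.*

*Proof.* Let $\mathfrak L$ be the norm closed Lie algebra generated by the $\sigma(t)$. It is the closed span of the nested commutators $[\sigma(t_n),[\dots,\sigma(t_1)]]$. So $\mathfrak L\Omega\subset\mathcal K_+$ by Lemmas 6.2 and 6.3.

We show by induction on $n$ that $B_1\cdots B_n\Omega\in\mathcal K_+$ for $B_i\in\mathfrak L$. Put $v=B_2\cdots B_n\Omega\in\mathcal K_+$. By norm continuity we may replace $B_1$ by $\int\eta(t)\tau_t(B_1)\,dt$ with $\hat\eta\in C_c^\infty$.

Split $\hat\eta$ into two pieces, supported in $(-\infty,0)$ and in $(-\epsilon,\infty)$. This splits the operator as $B'+B''$, with $B',B''\in\mathfrak L$. Since $B'\Omega=0$,
$$B'v=\sum_{k\ge2}B_2\cdots[B',B_k]\cdots B_n\Omega,$$
which lies in $\mathcal K_+$ by induction. The operator $B''$ lowers the energy by at most $\epsilon$, so $B''v\in1(L\ge-\epsilon)\mathcal K$. Let $\epsilon\to0$. ∎

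*Proof of Theorem 6.1.* Let $\mathcal N$ be the von Neumann algebra generated by $\mathfrak B$ on $\mathcal K$. It is invariant under $\operatorname{Ad}e^{itL}$, and $\mathcal N\Omega\subset\mathcal K_+$. We show that it contains the Weyl polynomials.

By (2.2) and (6.1), $t^{-1}(\sigma(t)-\sigma_z)\to i[H_S,\sigma_z]$ strongly on $\mathcal K$. This nonzero matrix and $\sigma_z$ generate $M_2(\mathbb C)$. So $M_2(\mathbb C)\subset\mathcal N$.

The operators $G_t=e^{itH}e^{-itH_1}\in\mathfrak E$ solve $\partial_tG_t=i\tau_t(H_S)G_t$. By (6.1) this equation also holds strongly on $\mathcal K$, so the Dyson series gives $G_t\in\mathcal N$. By (2.5),
$$W(2\sigma_zK(t))=G_t^*\,\tau_t(\sigma_x)\,G_t\,\sigma_x\in\mathcal N.$$
Hence $W(2K(t))\in\mathcal N$.

The set of $f\in H^1$ with $W(f)\in\mathcal N$ is an additive group. By (2.3) and (6.1), it is closed in $H^1$ for the $H^{1/2}$ norm. It therefore contains
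$$2\lambda\kappa_t=\lim_{n\to\infty}2n\big(K(t+\lambda/n)-K(t)\big)$$
for all real $\lambda,t$. Since $\hat\kappa$ has no zeros, the translates of $\kappa$ span a dense subspace of $H^{1/2}$. So all Weyl polynomials belong to $\mathcal N$.

Since $\bar\varphi$ is normal on $\mathcal M_\ell$, it follows that $\mathcal M_\ell\Omega\subset\mathcal K_+$. For $X\in\mathcal M\cap\mathfrak E$ we have $Z_\ell^*XZ_\ell\in\mathcal M_\ell$ and $\|Z_\ell^*XZ_\ell-X\|_-\le C_X\varepsilon_\ell$. Thus $X\Omega\in\mathcal K_+$.

The $*$-algebra $\mathcal M\cap\mathfrak E$ is weakly dense in $\mathcal M$, because it contains $Z_0YZ_0^*$ for every Weyl polynomial $Y\in\mathcal M_0$. Normality of $\bar\varphi$ on $\mathcal M$ completes the proof. ∎

## Section 7

### 7. Relaxation and the ground state energy

Let $\mathcal Z$ be the von Neumann algebra of $\tau$-invariant elements of $\mathcal M$.

**Proposition 7.1.** *If $\varphi$ has finite energy and is faithful on $\mathcal Z$, then the hypotheses of Section 3 hold for $\mathcal M$ acting on $\overline{\mathcal M\Omega}$.*

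*Proof.* This representation is normal by Corollary 5.2. It is faithful because $\mathcal M$ is a factor. Its space lies in $\mathcal K_+$ and is invariant under $e^{itL}$ for $t\ge0$, hence for all $t$ by Remark 3.4.

It remains to show that $\Omega$ is separating. The subspace $\overline{\mathcal M'\Omega}$ is invariant for $t\le0$, hence for all $t$. The projection $S$ onto it is the support of $\bar\varphi$ in $\mathcal M$. So $S\in\mathcal Z$ and $\varphi(S)=\bar\varphi(S)=1$. Therefore $S=1$. ∎

Such a $\varphi$ exists: take any faithful density matrix of finite energy.

**Theorem 7.2.** *Let $\rho$ be admissible. Then $\rho\circ\tau_t$ converges in norm on $\mathcal M$ and on every $\mathcal M_\ell$. For $X$ in any of these algebras, the weak limit $X^\infty$ of $\tau_t(X)$ exists and belongs to $\mathcal Z$, and $\rho(\tau_tX)\to\rho(X^\infty)$.*

*Proof.* For $\mathcal M$ this is Corollary 3.2.

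For $X\in\mathcal M_\ell$ and $n\ge\ell$, the operator $X_n=\tau_n(Z_nXZ_n^*)$ is in $\mathcal M$ by (4.1). By (4.2), for all $t$,
$$|\rho(\tau_{t+n}X)-\rho(\tau_tX_n)|\le C_\rho\,\varepsilon_n\|X\|.$$
So $\rho(\tau_tX)$ converges to $\lim_n\rho(X_n^\infty)$, uniformly for $\|X\|\le1$.

Vector states from $\mathcal Q$ are admissible. Hence $X^\infty$ exists and is the weak limit of the $X_n^\infty\in\mathcal Z$. Since $\rho$ is normal on $\mathcal M$, $\rho(X_n^\infty)\to\rho(X^\infty)$. ∎

We next show that no final state retains energy above $E=\inf\operatorname{spec}H$.

**Proposition 7.3.** *If $p\in\mathcal Z$ is a nonzero projection, then $\inf\operatorname{spec}H|_{\operatorname{Ran}p}=E$. Moreover $\dim\mathcal Z<\infty$.*

*Proof.* Suppose that $H\ge E+2\gamma$ on $\operatorname{Ran}p$, with $\gamma>0$. Take a unit vector $\psi$ with spectrum in $[E,E+\gamma]$. Let $q$ be the smallest projection in $\mathcal Z$ with $q\psi=\psi$. Then $q\le1-p$.

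Choose a density matrix $\varphi'$ of finite energy with support $1-q$, and put $\varphi=\frac12(|\psi\rangle\langle\psi|+\varphi')$. This state is faithful on $\mathcal Z$, so Proposition 7.1 applies to it.

Since $\mathcal M$ is a factor, there is $Y\in\mathcal M\cap\mathfrak E$ with $X=pYq\ne0$. Let $\hat\eta\in C_c^\infty(-\infty,\gamma)$. The operator $\int\eta(s)\tau_s(X)\,ds$ annihilates $\operatorname{Ran}(1-q)$. It also annihilates every $e^{-itH}\psi$, because $X$ raises the energy of such a vector by at least $\gamma$. The integral converges in $\|\cdot\|_-$ by (2.2), so $\hat\eta(L)X\Omega=0$. Lemma 3.3 gives $X=0$, a contradiction.

Thus every nonzero projection $p\in\mathcal Z$ supports a state of energy at most $E+1$. By (5.3), $\nu(p)\ge\frac12$, with $\nu$ independent of $p$. So an orthogonal family of nonzero projections in $\mathcal Z$ has at most $2\nu(1)$ members. ∎

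*Proof of Theorem A.* By Theorem 7.2 and Proposition 7.3, $B^\infty$ exists and has finite spectrum.

Let $b$ be an eigenvalue. For every $\epsilon>0$, its eigenspace contains a unit vector $\psi$ of energy at most $E+\epsilon$. Use $e^{-itH}\psi$ as a trial vector for $H+\lambda B$ and let $t\to\infty$. This gives $e(\lambda)\le e(0)+\epsilon+\lambda b$ for all real $\lambda$. Therefore
$$e'(0+)\le b\le e'(0-). \tag{7.1}$$

For small $\lambda>0$, Assumption O also holds for $H+\lambda B$. Let $\rho_\lambda$ be the state $\bar\varphi$ for that Hamiltonian, with initial vector $\uparrow\otimes\,\Omega_0$. By (7.1) for $H+\lambda B$, and by concavity,
$$\rho_\lambda(B)\le e'(\lambda-)\le e'(0+).$$
Let $\rho$ be a weak$^*$ limit point of $\rho_\lambda$ as $\lambda\downarrow0$. It is admissible by Corollary 5.2. It is $\tau$-invariant because $\|e^{it(H+\lambda B)}-e^{itH}\|\le\lambda|t|\,\|B\|$.

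Theorem 7.2 now gives $\rho(B^\infty)=\rho(B)\le e'(0+)$. Together with (7.1), this shows that $e'(0+)$ is the smallest eigenvalue. For the largest, replace $B$ by $-B$. ∎

## Section 8

### 8. Application: the localization transition

Here $H_S=-\frac\Delta2\sigma_x$. By Theorem A, the extreme eigenvalues of $\sigma_z^\infty$ are $\pm M$. This proves Theorem B(b), and the assertion about vectors in B(a). It remains to study $P(t)$.

For $t\ge0$, the unitary $Z_\ell^*\tau_t(Z_\ell\sigma_zZ_\ell^*)Z_\ell$ belongs to $\mathcal M_\ell$, by (4.1). So if $\rho$ and $\rho'$ have energy bound $\Lambda$, (4.2) gives
$$\sup_{t\ge0}|\rho(\tau_t\sigma_z)-\rho'(\tau_t\sigma_z)|\le\|(\rho-\rho')|_{\mathcal M_\ell}\|+C\sqrt\Lambda\,\varepsilon_\ell. \tag{8.1}$$

The vectors $\psi^T$ of (2.6) have uniformly bounded energy. By (2.5) they equal $\uparrow\otimes\,W(K(-T))\Omega_0$, up to a phase. In expectations on $\mathcal M_\ell$ we may replace $K(-T)$ by $\theta^{\ell+1}K(-T)$, which converges in $H^1$ by (2.4). So these states converge in norm on each $\mathcal M_\ell$, and any weak$^*$ limit point $\rho_\uparrow$ is admissible.

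By (8.1) the limit (2.6) exists. By Theorem 7.2,
$$P(t)=\rho_\uparrow(\tau_t\sigma_z)\longrightarrow\rho_\uparrow(\sigma_z^\infty).$$
This proves the convergence of $P(t)$ and completes B(a). Part (c) follows from the next two lemmas, by letting first $\Delta\to0$ and then $\ell\to\infty$.

**Lemma 8.1.** *For $0<\Delta\le1$ and all $\ell\ge0$,*
$$\inf_{t\ge0}P(t)\ge M-C_\ell\sqrt{1-M}-C\varepsilon_\ell,$$
*with constants independent of $\Delta$.*

*Proof.* Let $\varphi_t$ be the evolution of $\uparrow\otimes\,\Omega_0$ under $H-\lambda\sigma_z$, where $0<\lambda\le1$. Let $\rho_\lambda$ be its mean. By Theorem A and concavity, $\lim\varphi_t(\sigma_z)=\rho_\lambda(\sigma_z)\ge M$.

Put $\beta_r=\operatorname{Ad}e^{ir(H_f+j(\kappa))}$. If $X\in\mathcal A_\ell$ is a scalar Weyl polynomial, so is $\beta_rX$, with test functions supported in $(r-\ell,\infty)$. Hence
$$\frac d{dr}\varphi_{t-r}(\beta_rX)=i\varphi_{t-r}\big((1-\sigma_z)[j(\theta^{\ell+1-r}\kappa),\beta_rX]\big).$$
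By the Cauchy–Schwarz inequality, the right side is bounded by
$$C\|X\|\,\|\theta^{\ell+1-r}\kappa\|_{H^1}\big(1-\varphi_{t-r}(\sigma_z)\big)^{1/2}.$$
The $H^1$ norm is integrable in $r\ge0$, and $\varphi_0(\beta_tX)=\langle\psi^t,X\psi^t\rangle$. Integrate over $0\le r\le t$ and let $t\to\infty$. Dominated convergence and Kaplansky's theorem give
$$\|(\rho_\lambda-\rho_\uparrow)|_{\mathcal A_\ell}\|\le C_\ell\sqrt{1-M}.$$
The spin is $\downarrow$ with probability $0$ in $\rho_\uparrow$, and with probability at most $(1-M)/2$ in $\rho_\lambda$. So the same bound holds on $\mathcal M_\ell$, with a larger constant.

A weak$^*$ limit point $\rho$ of $\rho_\lambda$, as $\lambda\downarrow0$, obeys this bound too. It is $\tau$-invariant and has $\rho(\sigma_z)\ge M$. Apply (8.1) to $\rho$ and $\rho_\uparrow$. ∎

The last lemma concerns equilibrium only. It uses the following description of $M$ [SD, Sp].

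Consider the ferromagnetic Ising model on a finite interval of $\delta\mathbb Z$, with spins $\xi(t)=\pm1$ and plus boundary conditions. Its pair couplings are $\delta^2\int g^2e^{-\omega|t-t'|}d\omega$. There is an additional nearest neighbor coupling $J$, with $e^{-2J}=\delta\Delta/2$. As $\delta\to0$ and then the interval grows, the Gibbs measures converge to the plus state $\mu_\Delta$ on paths $\xi:\mathbb R\to\{\pm1\}$. This state is translation invariant and ergodic, and the mean of $\xi(0)$ is $M$.

**Lemma 8.2.** *If $M(\alpha,\Delta_0)>0$, then $M(\alpha,\Delta)\to1$ as $\Delta\to0$.*

*Proof.* Use the random cluster representation of the lattice model [Gr]. The mean of $\xi(0)$ is the probability that $0$ is connected to the boundary. Each $J$-edge is closed with probability at most $2e^{-2J}=\delta\Delta$. So all $J$-edges in $I=[-r,r]$ are open, except with probability at most $2r\Delta$.

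For $\Delta\le\Delta_0$, the probability that $I$ is connected to the boundary is at least its value at $\Delta_0$. Given that $I$ is not connected to the boundary, $\sum_I\xi$ has a symmetric law, so it is nonpositive with probability at least $\frac12$. Passing to the limit, we obtain
$$M(\alpha,\Delta)\ge1-2r\Delta-2\mu_{\Delta_0}\Big(\int_I\xi\,dt\le0\Big).$$
By ergodicity, the last term tends to zero as $r\to\infty$. ∎

This completes the proof of Theorem B.

**Remark.** The method gives no rate of convergence. I have not shown that $\pm M$ are the only eigenvalues of $\sigma_z^\infty$. For the particular preparation (2.6), positivity of $\lim P(t)$ is proved only for small $\Delta$, whereas parts (a) and (b) of Theorem B hold for all $\Delta$.
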